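# Near a triaxial ellipsoid, only ellipsoids have billiards of zero entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The billiard inside a triaxial ellipsoid of $\mathbb R^3$ is completely integrable and has zero topological entropy. We prove that every sufficiently smooth and sufficiently close surface is either another ellipsoid or has a billiard of positive topological entropy. This is a local Birkhoff theorem in dimension three that assumes no first integral and no invariant foliation. The perturbation need not be analytic, symmetric, or generic.

The proof takes place at the singular values of the caustic parameters. We show that any splitting of the whiskers of certain invariant circles creates entropy, however degenerate the splitting is. We then show that the associated Melnikov operator detects every deformation that is not quadratic.

## 1. Introduction

Convex billiards have been a testing ground for conservative dynamics since Birkhoff [Bi]. The conjecture named after him says that ellipses are the only integrable convex tables. Avila, De Simoi and Kaloshin [ADK] proved a local version near the circle, and Kaloshin and Sorrentino [KS] proved it near any ellipse. Koval [Ko] and Huang [Hu] weakened the hypotheses. Global results are due to Bialy and Mironov [BM], and a proof for tables foliated by caustics near the boundary has been announced in [O]. All these theorems are planar, and all assume a large family of invariant curves.

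There is a more dynamical question. Is every table other than an ellipse chaotic, in the sense of positive topological entropy? It is discussed in Gutkin's survey [Gu]. The theorems above do not answer it, because zero entropy is compatible with resonant islands whose separatrices do not split.

In higher dimensions the integrable model is the ellipsoid. Casas and Ramírez-Ros [CR] studied its frequency map and extended it to singular caustic parameters. Their conjectures on frequencies and winding numbers were settled by Dragović and Radnović [DR2]. The final section of [CR] points to the normally hyperbolic manifolds with doubled separatrices, and asks what perturbations do to the invariant objects of the ellipsoid.

Several classes of perturbations are known to be chaotic. Separatrices split under certain entire perturbations of ellipses [DeR] and of ellipsoids [DFR]; see also [BDR]. Positive entropy holds on a $C^2$-open and dense set of convex bodies [BDLGT]. These results leave room for exceptional tables arbitrarily close to an ellipsoid. We show that in $\mathbb R^3$ there are none near a triaxial one. Let

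$$Q=\{(x,y,z)\in\mathbb R^3: x^2/a+y^2/b+z^2/c=1\},\qquad 0<c<b<a .$$

**Theorem 1.** *There exist $r\in\mathbb N$ and a $C^r$-neighborhood $\mathcal U$ of $Q$ with the following property. If a surface in $\mathcal U$ is not an ellipsoid, then its billiard map has positive topological entropy on a compact invariant set of nongrazing trajectories.*

Billiards in triaxial ellipsoids have zero entropy. Hence *a table in $\mathcal U$ has zero entropy if and only if it is an ellipsoid.* In particular, a table in $\mathcal U$ whose billiard is merely topologically conjugate to that of a triaxial ellipsoid is an ellipsoid. We know of no earlier result of this kind for a full smooth neighborhood, even in the plane. We do not estimate $r$.

The reason behind the theorem is a count of variables. The chords that meet a focal conic form a three-dimensional separatrix, whereas a deformation of the table is a function of two variables. *Keeping the separatrix doubled is an overdetermined problem.*

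The scheme of recentering, linearizing and interpolating comes from [ADK, KS]. Entropy without transversality was obtained for surface maps by Burns and Weiss [BW], and our variational gluing follows ideas of Bessi [Be] and of Bolotin and Rabinowitz [BR]. Complex singularities of billiard Melnikov functions were used in [DeR, DFR]. The closest antecedent of our linear analysis is Huang's treatment of resonant caustics of ellipses [Hu]. In particular, the argument on poles and residues in subsection 5.3 has a planar counterpart there.

Section 2 describes two families of separatrices. In section 3 we prove that zero entropy makes the Melnikov function almost vanish on them. Sections 4 and 5 deal with the regularity and the classification of the solutions of the linear problem. Theorem 1 is proved in section 6. Three technical lemmas are proved in the appendices.

## 2. Preliminaries

### 2.1. Integrals and singular levels

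The facts in this subsection are classical; see [Mo, WWD, DR1, CR].

Put $D=\operatorname{diag}(1/a,1/b,1/c)$, $n=Dq$ and $\nu=\langle n,n\rangle$. The scalar product is extended bilinearly to $\mathbb C^3$. The phase space is $\{(q,p)\in T^*Q:|p|<1\}$, where $p$ is the tangential part of the outgoing unit velocity $v$. The billiard map $f$ is

$$q'=q+\frac{2Jv}{\langle Dv,v\rangle},\qquad v'=v-\frac{2Jn'}{\nu'},\qquad J=-\langle n,v\rangle. \tag{1}$$

The caustic parameters $\lambda_1,\lambda_2$ are commuting integrals, and $J^2=\lambda_1\lambda_2/abc$. We shall use the integral

$$F_c=v_z^2+\frac{(zv_x-xv_z)^2}{c-a}+\frac{(zv_y-yv_z)^2}{c-b}=\frac{(\lambda_1-c)(\lambda_2-c)}{(a-c)(b-c)}$$

and its analogue $F_b$. In elliptic coordinates $s_1\in[c,b]$, $s_2\in[b,a]$ on $Q$,

$$p=\pm P(s_1)\,ds_1\pm P(s_2)\,ds_2,\qquad 4P(s)^2=\frac{(\lambda_1-s)(\lambda_2-s)}{(a-s)(b-s)(c-s)}. \tag{2}$$

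Fix a small $\delta>0$. The levels of *type $b$* are $(\lambda_1,\lambda_2)=(\lambda,b)$ with $0<\lambda<\delta$. The levels of *type $c$* are $(\lambda_1,\lambda_2)=(c,\lambda)$ with $a-\delta<\lambda<a$. They have the following structure.

1. Each level consists of two circles and four cylinders. The circles carry the planar trajectories in $y=0$ (type $b$) or $z=0$ (type $c$). They are exchanged by the reversor $(q,p)\mapsto(q,-p)$ in type $b$, and by $f$ in type $c$. Two cylinders go from the first circle to the second, and two go back. A nearby regular level consists of two tori, each following a cycle of two cylinders.
2. The circles of type $e\in\{b,c\}$ sweep out annuli $\mathcal N_e$, on which $F_e$ and $dF_e$ vanish. Transversally, $F_e$ has a nondegenerate saddle. One action variable $I$ is smooth across the level. Its flow rotates the circles and the cylinders.
3. Near each level, $f^2$ is the time-one map of an analytic function $H$ of the integrals. In type $b$, $H=-4\int_0^{\lambda_1}P\,ds$, and $f$ is the time-$\frac12$ map. In type $c$, $H=-4\big(\int_0^{\min(c,\lambda_1)}+\int_{\max(c,\lambda_1)}^b\big)P\,ds$. The second integral is an action, which cancels the logarithmic singularity of the first.

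The planar rotation number is analytic in $\sqrt\lambda$ at $\lambda=0$, analytic at $\lambda=a$, and nonconstant. So the annuli have nonzero twist if $\delta$ is small. They are normally hyperbolic, because $f^2$ moves along the cylinders by a nonzero translation, as we check below.

Let $\Sigma_e$ be the union of the cylinders of type $e$, and $\Sigma=\Sigma_b\cup\Sigma_c$. All our estimates are locally uniform in $(a,b,c)$.

### 2.2. The cylinders of type $b$

Write $s(\varphi)=c+(a-c)\sin^2\varphi$, and define $\varphi_*\in(0,\pi/2)$ by $s(\varphi_*)=b$. Put $\alpha_j=|b-s(\varphi_j)|$. Up to constant factors,

$$x=\cos\varphi_1\cos\varphi_2,\qquad z=\sin\varphi_1\sin\varphi_2,\qquad y^2=\alpha_1\alpha_2 .$$

We parameterize $y>0$ by the rectangle $(-\varphi_*,\varphi_*)\times(\varphi_*,\pi-\varphi_*)$, and $y<0$ by $(\varphi_*,\pi-\varphi_*)\times(\pi-\varphi_*,\pi+\varphi_*)$. The metric is $(\alpha_1+\alpha_2)\sum_j s(\varphi_j)\,d\varphi_j^2/\alpha_j$. Therefore

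$$\|dg\|_{L^2}^2\asymp\iint\frac{\alpha_1|\partial_1g|^2+\alpha_2|\partial_2g|^2}{\sqrt{\alpha_1\alpha_2}}\,d\varphi_1d\varphi_2 . \tag{3}$$

One cylinder is $p=\sum_j\sqrt{s(\varphi_j)-\lambda}\,d\varphi_j$ over the two rectangles. They are glued along two lines, which lie over a pair of opposite umbilics. We also use its *mirror cylinder* under $z\mapsto-z$, which passes over the other two umbilics.

Differentiating $\int p$ with respect to $\lambda_1,\lambda_2$ gives coordinates that linearize the flows. We normalize them as

$$\theta=U_\lambda(\varphi_1)+U_\lambda(\varphi_2)\in\mathbb R/2\pi\mathbb Z,\qquad \tau=W_\lambda(\varphi_1)+W_\lambda(\varphi_2)\in\mathbb R .$$

Here $U'_\lambda$ is the multiple of $(s-\lambda)^{-1/2}$ with mean one, and

$$W'_\lambda=\frac{\sqrt{(a-b)(b-c)}}{b-s}\sqrt{\frac{s-\lambda}{b-\lambda}}+\mu U'_\lambda .$$

The number $\mu=\mu(\lambda)$ is chosen so that $W_\lambda-\frac12\log|\sin(\varphi+\varphi_*)/\sin(\varphi-\varphi_*)|$ is analytic and periodic. It is positive, since $(\sqrt{s-\lambda}-\sqrt{b-\lambda})/(b-s)<0$. At a fixed point of $Q$, the functions $\theta$ and $\tau$ are holomorphic in $\lambda$ near zero. They differ from their values at $\lambda=0$ by $O(\lambda)$, uniformly on $Q$.

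The flow of $F_b$ is a multiple of $\partial_\tau$, and the flow of $\lambda_1$ is a multiple of $V=\partial_\theta+\mu\partial_\tau$. By item 3, $f$ is the translation by a vector $(\rho,h)$ that is analytic in $t=\sqrt\lambda$, with

$$(\rho,h)=\rho_1t\,(1,\mu_0)+O(t^3),\qquad \rho_1\ne0,\quad\mu_0=\mu(0). \tag{4}$$

Put $U'_j=U'_\lambda(\varphi_j)$. Up to scalar factors bounded away from zero and infinity,

$$d\theta\,d\tau=\frac{\alpha_1+\alpha_2}{\alpha_1\alpha_2}\,d\varphi_1d\varphi_2,\qquad
\partial_\tau=\frac{\alpha_1\alpha_2(U_2'\partial_1-U_1'\partial_2)}{\alpha_1+\alpha_2},\qquad
V=\frac{\alpha_1U_1'\partial_1+\alpha_2U_2'\partial_2}{\alpha_1+\alpha_2}. \tag{5}$$

On the mirror cylinder the relative sign of $\partial_1$ and $\partial_2$ is reversed. Moreover,

$$C^{-1}(\alpha_1+\alpha_2)\le e^{|\tau|}\sqrt{\alpha_1\alpha_2}\le C .$$

We regard functions on $Q$ as functions on the phase space. Comparison with (3) gives, uniformly for small $\lambda$,

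$$\iint|\partial_\tau g|^2e^{|\tau|}d\theta\,d\tau\le C\|dg\|^2_{L^2}, \tag{6}$$

$$\|dg\|^2_{L^2}\le C\sum\iint|Vg|^2e^{|\tau|}d\theta\,d\tau, \tag{7}$$

where the sum is over the cylinder and its mirror.

### 2.3. The cylinders of type $c$

For $z\ne0$ write $p=p_xdx+p_ydy$ and $\hat p=(p_x,p_y,0)$. Then $v-\hat p$ is parallel to $n$, and substitution gives

$$F_c=\frac{z^2}{c}\Big(1-\frac{a\,p_x^2}{a-c}-\frac{b\,p_y^2}{b-c}\Big). \tag{8}$$

Along an orbit of $-F_c$ in $\Sigma_c$, the vector $\hat p$ is constant and $(x,y)$ runs over a straight segment with speed proportional to $z^2$. We call these orbits *characteristics*, and denote by $B$ the surface that parameterizes them.

After rescaling time by an integral, the successive impact points of $(\vartheta,\tau)\in B\times\mathbb R=\Sigma_c$ are

$$q_j=m_j+u_j\tanh(\tau-\tau_j)+w_j\operatorname{sech}(\tau-\tau_j),\qquad j\in\mathbb Z. \tag{9}$$

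The coefficients depend analytically on $\vartheta$. The vectors $m_j,u_j$ are horizontal, $w_j$ is vertical, and $\langle\hat p_j,Du_j\rangle>0$. Their derivatives in $\vartheta$, and those of $\tau_j$, grow at most polynomially in $j$. This is because the endpoint map conjugates the dynamics on $B$ to the integrable twist map on $\mathcal N_c$.

Each characteristic projects onto half of a vertical plane section $\mathcal C$ of $Q$. These sections form a small punctured disc around $\mathcal C_0=Q\cap\{x=0\}$, which corresponds to $\lambda=a$.

Let $\beta(w)=c\,w_x^2/(a-c)+c\,w_y^2/(b-c)$. On $\Sigma_c$ we have $1-\langle\hat p,\hat p\rangle=\beta(\hat p)>0$. The condition $\langle v,v\rangle=1$ gives

$$\beta(\hat p)\nu=J^2-\langle\hat p,n\rangle^2,\qquad
v_{\rm out}=\hat p-\frac{\beta(\hat p)\,n}{J-\langle\hat p,n\rangle},\qquad
v_{\rm in}=\hat p+\frac{\beta(\hat p)\,n}{J+\langle\hat p,n\rangle}. \tag{10}$$

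At $q_j$, the quantity $\langle\hat p,n\rangle$ is an increasing affine function of $\tanh(\tau-\tau_j)$. Its modulus is less than $J$ on $[-1,1]$. So each velocity has exactly one pole modulo $i\pi$, on the line $\operatorname{Im}\tau=\pi/2$. The outgoing velocity at $q_j$ is the incoming velocity at $q_{j+1}$. Hence there are real numbers

$$\tau_{j-1/2}<\tau_j<\tau_{j+1/2} \tag{11}$$

such that the zeros of $\nu(q_j)$ are $\tau_{j\pm1/2}+i\pi/2$ modulo $i\pi$. The gaps in (11) are bounded below, by closeness to $\mathcal C_0$. In particular, there is $y_0>0$ such that each trajectory in $\Sigma_c$ has at most one impact with $|y|\le y_0$.

### 2.4. Perturbations

We write a nearby surface as $Q_g=\{q+g(q)n(q):q\in Q\}$, and transport its billiard map to a map $f_g$ on $T^*Q$. The tangent space to the family of ellipsoids is the nine-dimensional space

$$\mathcal P=\{R/\nu: R\text{ is a polynomial of degree at most two}\}.$$

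The *Melnikov function* is

$$\mathcal Mg=\sum_{j\in\mathbb Z}(\partial_\tau g)\circ f^j:\Sigma\to\mathbb R .$$

The series converges, since $\partial_\tau g=O(e^{-|\tau|}\|g\|_{C^1})$.

## 3. Entropy and splitting

**Proposition 2.** *For each compact $K\subset\Sigma$ there are $r_0,\kappa,C>0$ with the following property. If $\epsilon=\|g\|_{C^{r_0}}$ is small and $f_g$ has zero entropy on every compact invariant set of nongrazing trajectories, then $\sup_K|\mathcal Mg|\le C\epsilon^{1+\kappa}$.*

### 3.1. Splitting potentials

Near the levels that meet $K$, the exact symplectic map $f_g^2$ is the time-one map of a one-periodic Hamiltonian $H+O(\epsilon)$. In this section $t$ denotes its time, and angles have period one.

The annuli $\mathcal N_e$ persist as $O(\epsilon)$-close symplectic normally hyperbolic manifolds [Fe, DLS]. Apply the KAM theorem [Pö] to one of them. For some $\kappa_0>0$, it gives an $\epsilon^{\kappa_0}$-dense set of values of $\lambda$ whose circles persist. Each persistent circle $\gamma$ has a Diophantine rotation number $\omega$ and a twist $A\ne0$. It is $O(\epsilon^{\kappa_0})$-close to the original circle, with as many derivatives as we need.

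Let $\gamma'$ be the image of $\gamma$ under the reversor in type $b$, or under $f_g$ in type $c$. Orient both circles as the flow of $I$ does. They have the same rotation number, twist, action $\oint p\,dq$, and mean chord length.

Cut one of the four cylinders along an orbit of $I$ by a small hypersurface $\Pi$ transverse to the flow of $H$. Then $\Pi\times\mathbb R/\mathbb Z$ is a four-dimensional symplectic section of the extended phase space. The unstable whisker of one circle and the stable whisker of the other meet it in two close Lagrangian tori.

Identify a neighborhood of the unstable torus with a neighborhood of the zero section of $T^*\mathbb T^2$, with fibers inside the sets $t=\text{const}$. The stable torus is the graph of a closed form. This form is exact. Indeed, by Stokes' theorem along the whiskers, its periods are the differences of the periods of the Poincaré–Cartan form on the suspensions of $\gamma$ and $\gamma'$. Those periods are determined by the action, the rotation number and the mean chord length.

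We write the form as $-dL$. The whiskers coincide if and only if the *splitting potential* $L$ is constant.

### 3.2. Passages near the circles

A point of a whisker is asymptotic to an orbit $\theta=\phi+\omega t$ on a suspended circle. This defines two phases $\phi^u,\phi^s$ on the universal cover $\mathbb R^2$ of the base $\mathbb T^2$. Both $(\phi^u,t)$ and $(\phi^s,t)$ are global charts, with the same orientation. In either chart, $(j,l)\in\mathbb Z^2$ acts by

$$(\phi,t)\mapsto(\phi+j-\omega l,\ t+l).$$

Let $\zeta,\zeta'$ be points in the planes of two consecutive cylinders. We use $\phi=\phi^s(\zeta)$ and $\phi'=\phi^u(\zeta')$, and put $\Delta=\phi'-\phi$ and $T=t'-t$. After changing the sign of all momenta and generating functions, we may assume that $A>0$.

**Lemma 3.** *Every cylinder belongs to a cycle of two cylinders whose two passages have the following property. Given $\Delta_0\ge1$, there is $T_0$ such that on $\{|\Delta|\le\Delta_0,\ T\ge T_0\}$ the passage has a $\mathbb Z^2$-invariant generating function $S(\zeta,\zeta')$. That is, an orbit joins the point over $\zeta$ with momentum $-dL-\partial_\zeta S$ to the point over $\zeta'$ with momentum $\partial_{\zeta'}S$. The function $S$ does not depend on $\Delta_0$, and:*

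1. *Both $-\partial_\phi S$ and $\partial_{\phi'}S$ equal $\Delta/(AT)+O(T^{-2})$. Both $\partial_tS$ and $\partial_{t'}S$ are $O(T^{-2})$, and $S=O(T^{-1})$.*
2. *$S>0$. If $\partial_\phi S=0$ then $\partial_tS>0$, and if $\partial_{\phi'}S=0$ then $\partial_{t'}S<0$.*

The proof is in appendix A.

### 3.3. Any splitting creates entropy

**Lemma 4.** *If some splitting potential is not constant, then $f_g$ has positive entropy on a compact invariant set near the level.*

*Proof.* Let $L_0,L_1$ be the potentials along the cycle of lemma 3, and $S_0,S_1$ its generating functions. Their indices are taken modulo two. Critical points of

$$\mathcal A=\sum_{j=0}^{2m-1}\big(L_j(\zeta_j)+S_j(\zeta_j,\zeta_{j+1})\big),\qquad\zeta_{2m}\in\zeta_0+\mathbb Z^2,$$

are periodic orbits.

Let $T_*$ be a large integer. Choose $w_1,w_2\in\mathbb Z^2$ that shift $\phi$ by at most one, and shift $t$ by $T_*$ and $2T_*$, respectively. For a word $(e_0,\dots,e_{m-1})\in\{1,2\}^m$, put $d_k=w_{e_0}+\dots+w_{e_{k-1}}$. We shall find a critical chain with

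$$t_{2k+2}-t_{2k}=e_kT_*+O(\Delta_0). \tag{12}$$

The constants are chosen in the order $\Delta_0,T_0,T_*$, independently of the word.

*First case: a regular level of one potential, say $L_0$, contains a noncontractible circle.*

The adjacent component of the sublevel set lies in an annulus. It lifts to a closed strip $Z$, invariant under some $w_0\in\mathbb Z^2\setminus\{0\}$, with compact quotient. Since $\omega$ is irrational, $w_0$ shifts $\phi$ by a nonzero amount.

Minimize $\mathcal A$ subject to

$$\zeta_{2k}\in Z+d_k,\qquad \zeta_{2m}\in\zeta_0+d_m+\mathbb Zw_0,\qquad |\Delta_j|\le\Delta_0,\qquad T_j\ge T_0,$$

where $\Delta_j,T_j$ refer to the $j$-th link. These constraints imply (12). They define a nonempty set that is compact modulo $w_0$.

Compare a minimizer with the following chain. Translate $\zeta_{2k+2},\dots,\zeta_{2m}$ by a multiple of $w_0$, so that $\zeta_{2k}$ and $\zeta_{2k+2}$ have bounded phase difference. Replace $\zeta_{2k+1}$ by a minimum of $L_1$ at bounded distance from their midpoint. Only two links and one value of $L_1$ change. Hence the minimizer satisfies

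$$S_0(\zeta_{2k},\zeta_{2k+1})+S_1(\zeta_{2k+1},\zeta_{2k+2})\le C/T_*,$$

with $C$ independent of $\Delta_0$.

Both terms are positive. The links of bounded duration form a compact set modulo $\mathbb Z^2$, so the durations of all links tend to infinity with $T_*$, uniformly. If a link had $|\Delta|=\Delta_0$, integration of item 1 of lemma 3 would give $S\ge\Delta_0^2/(12AT_*)$. This is impossible for large $\Delta_0$. Finally, $\zeta_{2k}$ is not on the boundary of its strip. There $L_0$ decreases inwards at a definite rate, while the derivatives of the links are small. Thus no constraint is active, and the minimizer is critical.

*Second case: all regular level circles of both potentials are contractible.*

We may assume that $L_0$ is not constant. By Sard's theorem, there is a closed disc $Z\subset\mathbb R^2$ bounded by a regular level circle of $L_0$. We confine $\zeta_{2k}$ to $Z+d_k$.

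If $L_1$ is not constant, we confine $\zeta_{2k+1}$ to a similar disc for $L_1$, placed about halfway between its neighbors. If $L_1$ is constant, we confine it to the rectangle

$$|\phi^u-\bar\phi_k|\le\Delta_0/2,\qquad \bar t_k+2T_0\le t\le\bar t_{k+1}-2T_0,$$

where $(\bar\phi_k,\bar t_k)$ is a point of $Z+d_k$.

Choose signs $\varepsilon_j$ so that $\varepsilon_jL_j$ increases outwards on the boundary of each disc, and put $\varepsilon_j=1$ for rectangles. Identify the discs with round ones. Apply Brouwer's theorem to the map $\zeta\mapsto\zeta-(\varepsilon_j\partial_{\zeta_j}\mathcal A)_j$ followed by the nearest-point projection onto the product. We get a chain at which each $\varepsilon_j\partial_{\zeta_j}\mathcal A$ is nonnegative on all inward directions.

This excludes the boundaries of the discs, since the derivatives of the links are small. By item 1 of lemma 3, it also excludes the sides $\phi^u=\text{const}$ of the rectangles. So $\partial_\phi\mathcal A=0$ in each rectangle.

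On the side $t=\bar t_k+2T_0$, the derivatives of the long link are $O(1/T_*)$. Hence the short link has $\partial_{\phi'}S=O(1/T_*)$. By item 2 and compactness, its derivative $\partial_{t'}S$ is negative and bounded away from zero. So $\mathcal A$ decreases inwards, a contradiction. The opposite side is excluded in the same way. The chain is therefore interior and critical.

In both cases we obtain $2^m$ periodic orbits in a fixed compact set. Two orbits that stay close cross the first section at nearly the same times. By (12), different words therefore give orbits that separate by a fixed distance within time $3mT_*+1$. The closure of all these orbits has positive entropy. ∎

### 3.4. Proof of proposition 2

By lemma 4, the whiskers coincide for every persistent circle. So each $\xi\in K$ is $O(\epsilon^{\kappa_0})$-close to a point $\xi'$ such that

$$\operatorname{dist}(f_g^j\xi',\mathcal N_e)\le C(e^{-\sigma|j|}+\epsilon),\qquad j\in\mathbb Z,$$

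for a fixed $\sigma>0$. The generating function of $f_g$ is the chord length, which equals $|q'-q|+J\,(g(q)+g(q'))+O(\epsilon^2)$. If $X$ is the Hamiltonian field of $F_e$, it follows that

$$F_e\circ f_g-F_e=\pm J\,\big(Xg+(Xg)\circ f\big)+O(\epsilon^2),$$

with a fixed sign.

Sum this identity along the orbit of $\xi'$ over $|j|\le\sigma^{-1}|\log\epsilon|$. The left side gives $O(\epsilon^2)$, because $F_e$ vanishes to second order on $\mathcal N_e$. Let $\kappa_1>0$ be small. For $|j|\le\kappa_1|\log\epsilon|$, we may replace $f^j_g\xi'$ by $f^j\xi$, since they are $O(\epsilon^{\kappa_0/2})$-close. The remaining terms, and the tail of the series $\mathcal Mg(\xi)$, are $O(\epsilon^{1+\sigma\kappa_1})$, because $X$ vanishes on $\mathcal N_e$. Finally, $X$ is a nonzero multiple of $\partial_\tau$ on each cylinder. ∎

## 4. Regularity of approximate solutions

We call a sequence of functions $g_m$ *approximately null* if, for every $r$ and every compact $K\subset\Sigma$,

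$$\|g_m\|_{H^1}=1,\qquad \lim_{m\to\infty}\|g_m\|_{C^r}^{\,r}\,\sup_K|\mathcal Mg_m|=0. \tag{13}$$

The ellipsoid may depend on $m$, provided that it converges to $Q$. All our coordinates then converge smoothly, so we omit this dependence.

Consider a cylinder of type $b$ with $\lambda=t^2$. For $k\in\mathbb Z$ and $|\operatorname{Im}\xi|<1$, define

$$\Phi_m(k,\xi,t)=\iint\partial_\tau g_m\;e^{-ik\theta-i\xi\tau}\,d\theta\,d\tau,\qquad N=|k|+|\xi| .$$

On the lines $\operatorname{Im}\xi=\pm1/2$, this is the Fourier transform of $e^{\pm\tau/2}\partial_\tau g_m$. By (6), it is bounded in $L^2$ with respect to $(k,\operatorname{Re}\xi)$.

The Melnikov function controls $\Phi_m$ at the resonances $k\rho+\xi h\in2\pi\mathbb Z$. The frequencies $(\rho,h)$ vary like $\sqrt\lambda$, whereas the coordinates vary only like $\lambda$. So the resonances oversample $\Phi_m$ as a function of $t$. Appendix B turns this into the following lemma.

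**Lemma 5.** *There is $C_0$ such that, for every small fixed $t_*>0$, there are $N_0,\sigma>0$ with the following property. On the set*

$$\Omega=\{(k,\xi):|\operatorname{Im}\xi|=\tfrac12,\ N\ge N_0,\ |k+\mu_0\xi|\ge C_0t_*N\},$$

*any approximately null sequence admits a decomposition $\Phi_m(\cdot,\cdot,t_*)=\Phi_m'+\Phi_m''$ such that $e^{\sigma N}\Phi_m''$ is bounded in $L^2$, and $N^r\Phi'_m\to0$ in $L^2$ for every $r$.*

**Proposition 6.** *Let $g_m$ be approximately null and converge weakly in $H^1$ to $g$.*

1. *On compact subsets of $\{y\ne0\}$, $g_m\to g$ with all derivatives, and $g$ is real analytic there.*
2. *The function $g$ is smooth on the projection of $\Sigma_c$, and $\mathcal Mg=0$ on $\Sigma_c$.*
3. *If $g=0$, then $dg_m\to0$ uniformly near $(0,0,\sqrt c)$.*

*Proof.* Take a nonzero covector $\eta$ at a point with $y\ne0$. By (5), the fields $V$ of the two mirror cylinders are independent at $\lambda=0$. Choose one with $\eta(V)\ne0$. For small $t_*$, the direction of $\eta$ lies in the interior of the cone defining $\Omega$. By (5), the direction of $\partial_\tau$ varies strictly with $\lambda$, so we can also arrange that $\eta(\partial_\tau)\ne0$.

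Lemma 5 shows that $\partial_\tau g_m$ is microlocally bounded at $\eta$ in every Sobolev space. It also shows that the Fourier transform of $e^{\tau/2}\partial_\tau g$ decays exponentially in that cone. So $\eta$ is not in the analytic wave front set of $\partial_\tau g$. Since $\partial_\tau$ is elliptic at $\eta$, the same conclusions hold for $g_m$ and $g$; see [Hö, ch. 8]. This proves item 1.

Near a point of $\Sigma_c$ with $q_0\in\{y=0\}$, all the other impacts have $|y|>y_0$. In the identity

$$\partial_\tau(g_m\circ q_0)=\mathcal Mg_m-\sum_{j\ne0}\partial_\tau(g_m\circ q_j),$$

the right side converges uniformly to a smooth function, by item 1. Two characteristics through the same point of $Q$ give two independent directional derivatives. Items 2 and 3 follow. ∎

## 5. The kernel of the Melnikov operator

**Proposition 7.** *Let $g$ be analytic on $\{y\ne0\}$ and smooth on the projection of $\Sigma_c$. If $\mathcal Mg=0$ on $\Sigma_c$, then $g$ coincides on $\{y\neq0\}$ with an element of $\mathcal P$.*

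We shall continue $g$ along the complexified sections $\mathcal C$. By (9), each $q_j$ is a holomorphic map from a complex neighborhood of $B\times\mathbb C$ to the complex projective quadric. It is a submersion, because $\partial_\tau q_j\neq0$ and the common point of all vertical planes is not on the quadric.

Let $X_j$ be a local nonvanishing vector field spanning $\ker dq_j$, and put $X_*=\partial_\tau$. The functions $G_j=g\circ q_j$ satisfy $X_jG_j=0$. We call a function *regular* if it is smooth in the real variable $\vartheta$ and holomorphic in $\tau$.

### 5.1. No common integral manifolds

**Lemma 8.** *Near a point of $B\times\mathbb C$ where $q_0$ is finite and $\nu(q_0)\ne0$, there is no complex curve or surface to which both $X_0$ and another $X_j$, $j\in(\mathbb Z\setminus\{0\})\cup\{*\}$, are tangent.*

*Proof.* The direction of $dq_0(\partial_\tau)$ turns at a nonzero rate along a fiber of $q_0$. So $X_0$ and $X_*$ span a contact structure, which settles $j=*$.

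Let $j\in\mathbb Z\setminus\{0\}$, and let $q$ be close to $q_0$. Its coordinate $z$ is nonzero by (9). On the tangent plane at $q$,

$$F_c=\frac{c^2\big(\langle v,v\rangle-ab\,\nu\langle Dv,v\rangle\big)}{(a-c)(b-c)} .$$

The determinant of this form relative to $\langle v,v\rangle$ is a nonzero multiple of $z^2$. So it has two distinct null directions. Call one of them *good* if it contains a vector with $\langle v,v\rangle=1$. Such a vector has $\langle Dv,v\rangle\neq0$.

A null direction that is not good is one of the eight isotropic rulings of the quadric. Two of those meet only at the complex umbilics, and our complexified sections contain no finite umbilic. Indeed, those with $x\ne0$ are away from $\mathcal C_0$. Those with $x=0$ have $y^2=b(b-a)/(b-c)<0$, so they lie in no real vertical plane other than $x=0$. Hence $q$ has a good direction. Moreover, a generic point of any curve near $q_0$ has a good direction transverse to that curve.

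The fiber over $q$ is a piece of the algebraic curve $\{v:\langle v,v\rangle=1,\ F_c=0\}$. The map $v\mapsto\hat p$ is finite and of degree two onto the conic defined by (8). Its two sheets meet where $J=0$. Therefore every irreducible component of the curve passes through every good unit vector $v$.

Near $(q,v)$, the map (1) and its inverse are holomorphic and fix $\{J=0\}$ pointwise. Thus

$$q_j=q+\frac{2jJ\,v}{\langle Dv,v\rangle}+o(J).$$

So $q_j$ maps each component onto a curve through $q$, with a branch tangent to each good direction. In particular, $q_j$ is not constant on any fiber of $q_0$. This excludes common integral curves.

Suppose that there is a common integral surface. Locally, its images under $q_0$ and $q_j$ are irreducible curves $\Gamma$ and $\Gamma'$. For every $q\in\Gamma$, the fiber over $q$ is mapped nonconstantly into $\Gamma'$. Hence $\Gamma'$ lies in an irreducible algebraic curve, independent of $q$, which passes through every $q\in\Gamma$ tangentially to all its good directions. At a generic $q\in\Gamma$, this algebraic curve is smooth and coincides with $\Gamma$. This contradicts the existence of a transverse good direction. ∎

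### 5.2. Continuation along the sections

Fix a small open set of $B$ and a range $|\operatorname{Re}\tau|\le R$. For $|j|>j_0$, the points $q_j$ are exponentially close to the real endpoints of their half-ellipses. Those endpoints lie near $(0,\pm\sqrt b,0)$, where $g$ is analytic. So the equation $\mathcal Mg=0$ reads

$$\sum_{|j|\le j_0}G_j+G_*=E,\qquad X_*G_*=0,$$

where $E=-\sum_{|j|>j_0}\big(G_j(\vartheta,\tau)-G_j(\vartheta,0)\big)$ is regular.

Lemma 8 holds with any index in place of $0$. Together with lemma 10 of appendix C, it gives a monic linear differential equation in $\tau$ for $G_j$ near each point where $q_j$ is finite and $\nu(q_j)\ne0$. Its coefficients and its right side are regular. The relations among the $G_j$ persist under continuation in $\tau$, and $R$ is arbitrary.

Therefore every $G_j$ extends regularly to the strip $|\operatorname{Im}\tau|<\pi/2$. It also extends across the boundary of the strip outside the segments

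$$[\tau_{j-1/2},\tau_{j+1/2}]\pm i\pi/2. \tag{14}$$

The other half of the section corresponds to $\operatorname{Im}\tau=\pi$, and gives in the same way an extension to $\pi/2<\operatorname{Im}\tau<3\pi/2$. The two extensions agree for large $|\operatorname{Re}\tau|$, because $g$ is analytic at the endpoints. Thus $G_j$ is regular on $\mathbb C/2\pi i\mathbb Z$ minus the segments (14), and $\sum_j\partial_\tau G_j=0$ in both strips.

By (11), the segments of different indices have disjoint interiors. So the formula $\partial_\tau G_j=-\sum_{l\ne j}\partial_\tau G_l$ extends $\partial_\tau G_j$ across the interior of its own segments. We conclude that $d(g|_{\mathcal C})$ extends to a holomorphic form on the projective conic minus the four points where $\nu=0$.

### 5.3. Poles and residues

Up to reversing the characteristic, each of these four points corresponds to $\tau=\tau_{1/2}\pm i\pi/2$. There $\langle\hat p,n\rangle=J\ne0$, and the sum $G_0+G_1$ of any two local branches is regular.

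Put $\nu_1=\langle Dn,n\rangle$ and $\ell=(n_y,-n_x,0)$. On $\mathcal C_0\cap\{\nu=0\}$, the numbers $\nu_1$, $n_z$ and $\beta(\ell)$ are nonzero. So they are nonzero at our point if $\delta$ is small.

The vector $w=\hat p/\langle\hat p,n\rangle$ runs over a line $w=w^0(q)+\varsigma\,\ell(q)$. We use $(q,\varsigma)$ as local coordinates, with $q=q_0$ and $X_0=\partial_\varsigma$.

Let $u=\nu/(J+\langle\hat p,n\rangle)$. By (10), $v_{\rm out}=\hat p-n/u$ and $2Ju=\nu+\beta(u\hat p)$. Also $u\hat p=\nu w/2+O(\nu^2)$. Substitution in (1) gives

$$q_1=q-\frac{\nu}{\nu_1}\,n+\frac{\nu^2}{\nu_1}\Big[\frac w2-\Big(\frac{\beta(w)}4+\frac{\langle Dn,w\rangle}{\nu_1}\Big)n\Big]+O(\nu^3). \tag{15}$$

On $\{\nu=0\}$, the derivative $\partial_qq_1$ is a linear involution that does not depend on $\varsigma$. Hence we can take

$$X_1=\partial_\varsigma+\nu^2Y,\qquad [X_0,X_1]=\nu^2\partial_\varsigma Y,$$

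where $Y(q,\varsigma)$ is a holomorphic field tangent to the quadric. The first two $\varsigma$-derivatives of the bracket in (15) are $\ell/2$ plus a multiple of $n$, and $-\beta(\ell)n/2$. They are independent. So $X_0$, $Y$ and $\partial_\varsigma Y$ form a frame.

Now $X_0G_0=0$, and $X_1G_0=X_1(G_0+G_1)$ is regular. Hence $[X_0,X_1]G_0$ is regular too. Therefore $\nu^2dG_0$ is regular.

Since $\nu$ has a simple zero in $\tau$, the derivative $\partial_\tau G_0$ has at most a double pole. Its residue does not depend on $\vartheta$, because the $\vartheta$-derivatives of $G_0$ are single-valued.

The sections $\mathcal C$ form a connected family. So the residue at a point of $\mathcal C\cap\{\nu=0\}$ depends only on the nearby point of $\mathcal C_0\cap\{\nu=0\}$. By (15), $q_1=q_0$ at the pole. Thus $\partial_\tau G_0$ and $\partial_\tau G_1$ have the same residue. Their sum is regular, so this residue is zero.

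### 5.4. Proof of proposition 7

We have shown that $g|_{\mathcal C}$ is a rational function, with at most simple poles on $\{\nu=0\}$ and no other poles. Hence $\nu g|_{\mathcal C}$ is the restriction of a polynomial of degree at most two.

Near $(0,0,\pm\sqrt c)$, write $\nu g=R_0(x,y)+zR_1(x,y)$. Along an open set of lines through each point near the origin, $R_0$ has degree at most two and $R_1$ has degree at most one. So the third derivatives of $R_0$ and the second derivatives of $R_1$ vanish. Thus $\nu g$ is a quadratic polynomial near these two points. By analyticity, it is the same polynomial on $y>0$ and on $y<0$. ∎

## 6. Proof of the main theorem

### 6.1. No concentration on the middle ellipse

**Proposition 9.** *No approximately null sequence is $L^2$-orthogonal to $\mathcal P$.*

*Proof.* Suppose that $g_m$ is such a sequence. By propositions 6 and 7, its weak limits lie in $\mathcal P\cap\mathcal P^\perp$. So $g_m$ converges weakly to zero in $H^1$. It suffices to prove that $\|dg_m\|_{L^2}\to0$.

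Fix a small $t_*$, and work on either of the two mirror cylinders with $\lambda=t_*^2$. We treat the line $\operatorname{Im}\xi=1/2$; the other line is symmetric.

*Bounded frequencies.* Put $u_m=e^{\tau/2}\partial_\tau g_m$. Let $\Theta$ be a small arc of angles whose lines end near $(0,0,\sqrt c)$ as $\tau\to+\infty$. Then $u_m\to0$ in $L^2(\Theta\times\mathbb R)$. For large $\tau$ this follows from item 3 of proposition 6, and for bounded $\tau$ from item 1. By (6), the norm over $\tau<-R$ is $O(e^{-R})$.

Apply the Fourier cutoff $|\operatorname{Re}\xi|\le R'$, which commutes with restriction to $\Theta$. In this range all large $|k|$ belong to $\Omega$. By lemma 5, the result is the sum of a null sequence and a bounded sequence of $L^2(\mathbb R)$-valued functions holomorphic in a fixed strip around the $\theta$-circle. The latter tends to zero on $\Theta$, hence on the whole circle by the two-constants theorem. Thus

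$$\|\Phi_m\|_{L^2(|\operatorname{Re}\xi|\le R')}\to0\qquad\text{for every }R'. \tag{16}$$

*Traces.* Let $g^\pm(\theta)=\lim_{\tau\to\pm\infty}g$. Each of these is the restriction of $g$ to the ellipse $y=0$, in a smooth parameterization. Let $\chi$ be a bump function with integral one, and $\chi_1(\tau)=\int_{-\infty}^\tau\chi$. Then

$$g_m^+=\int\chi\,g_m\,d\tau+\int\chi_1e^{-\tau/2}\,u_m\,d\tau .$$

The function $\chi_1e^{-\tau/2}$ is a Schwartz function, and $|k|\le C|\xi|+N_0$ outside $\Omega$. By lemma 5, the second integral is bounded in every $C^r$. By proposition 6, so is the first, away from the two angles of the umbilics. The mirror cylinder covers those two umbilics.

Hence the traces of $g_m$ on $y=0$ are bounded in every $C^r$. They tend weakly to zero, so they have extensions $\tilde g_m\to0$ in $C^2(Q)$.

*The gradient.* The Fourier transform of $e^{\tau/2}V(g_m-g_m^+)$ is $(k+\mu\xi)\Phi_m/\xi$. It tends to zero in $L^2$ on bounded sets by (16), and then on $\Omega$ by lemma 5. On the remaining set, $|k+\mu\xi|\le Ct_*|\xi|$. By (6),

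$$\limsup_{m\to\infty}\big\|e^{\pm\tau/2}V(g_m-g_m^\pm)\big\|_{L^2}\le Ct_*,$$

where $C$ does not depend on $t_*$.

The same norms for $\tilde g_m$ tend to zero, and $g_m-\tilde g_m$ has zero trace. Applying (7) to $g_m-\tilde g_m$ gives $\limsup\|dg_m\|_{L^2}\le Ct_*$. Since $t_*$ is arbitrarily small, the proof is complete. ∎

### 6.2. Proof of theorem 1

Suppose that the theorem is false. For every large $m$ there is then a $C^m$ surface, $1/m$-close to $Q$ in $C^m$, which is not an ellipsoid and has zero entropy on all compact invariant sets of nongrazing trajectories.

Recall that $\mathcal P$ is the tangent space to the family of ellipsoids. By the implicit function theorem, we can write this surface as the graph of a function $\hat g_m\perp\mathcal P$ over an ellipsoid $Q_m\to Q$. We put $Q_m$ in standard position by a rigid motion. Then $\hat g_m\to0$ in every $C^r$, and $\epsilon_m=\|\hat g_m\|_{H^1}>0$.

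Sobolev interpolation gives

$$\|\hat g_m\|_{C^r}\le C_{r,\sigma}\,\epsilon_m^{1-\sigma}$$

for all $r$, all $\sigma>0$ and all large $m$. Put $g_m=\hat g_m/\epsilon_m$. For each compact $K\subset\Sigma$, proposition 2 yields

$$\sup_K|\mathcal Mg_m|=O(\epsilon_m^{\kappa/2}),\qquad \|g_m\|_{C^r}=O(\epsilon_m^{-\sigma}),$$

where $\kappa$ depends only on $K$, and $r,\sigma$ are arbitrary. So $g_m$ is approximately null and orthogonal to $\mathcal P$. This contradicts proposition 9. ∎

## 7. Conclusion and further questions

Near a triaxial ellipsoid, a billiard is either an ellipsoid or chaotic. The entropy is found close to trajectories that meet a focal conic. Three questions remain.

First, does the theorem hold in $\mathbb R^d$ for $d\ge4$? The linear problem is even more overdetermined there. However, lemma 4 uses the topology of level curves on a two-torus and the sign of a scalar twist.

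Second, what happens near ellipsoids of revolution, and near the sphere? Some or all of the separatrices used here disappear.

Third, is there a planar analogue? The separatrix of an ellipse has the same dimension as the table, so our count of variables gives no obstruction.

## Appendix A. Proof of lemma 3

Since $\omega$ is Diophantine, the Hamiltonian on the perturbed annulus has the Birkhoff normal form $\omega I+AI^2/2+O(I^3)$ near the circle $I=0$. For $I=O(1/T)$, its flow over time $T$ satisfies

$$I'=I+O(T^{-2}),\qquad \phi'-\phi=AIT+O(T^{-1}). \tag{17}$$

In the variables $(\phi,TI)$, both errors are $O(1/T)$ with their first derivatives.

Use Fenichel coordinates near the annulus, in which its stable and unstable fibers are straight. We need the Shilnikov–Deng lemma [De, Sc] in the following form. An orbit that passes from the entry section to the exit section is determined by its initial center coordinates and its long passage time $T$. Its initial unstable coordinate, its final stable coordinate, and the difference between its final center coordinates and the inner flow are $O(e^{-\sigma T})$ with their first derivatives.

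By (17), we can solve for $I=\Delta/(AT)+O(T^{-2})$. So the passage relation is a graph over $(\zeta,\zeta')$. Let $(p_\phi,p_t)$ be the entry momenta, measured from the stable torus, and let $u$ be the unstable coordinate.

On the stable manifold of the annulus, the two-form is the pullback of the one on the annulus [DLS]. At $I=0$ it equals $dI\wedge d\phi$. Hence

$$p_\phi=I+O(I^2+|u|),\qquad p_t=O(I^2+|u|).$$

The same holds at the exit.

The relation is Lagrangian and its domain is convex, so it has a generating function $S$. The estimates on its derivatives follow from the formulas above. They imply that $S$ has a limit as $t'\to\infty$, independent of the other variables. We normalize this limit to zero. Then $S=O(1/T)$, and $S$ is $\mathbb Z^2$-invariant. This proves item 1.

The hypersurface $p_\phi=0$ meets $u=0$ transversally along the stable torus. On it, $p_t/u$ therefore has a fixed sign. The sign of $u$ selects the outgoing cylinder. So we can choose that cylinder in such a way that $\partial_tS>0$ wherever $\partial_\phi S=0$.

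In the unperturbed system, the linear part of $p_t$ is, up to a fixed sign,

$$dH-\omega\,dI=(\partial H/\partial F_e)\,dF_e .$$

Thus our rule selects the same sign of $F_e$ on all four cylinders. By item 1 of subsection 2.1, it produces cycles of length two.

Fix $\zeta'$. By item 1, the minimum of $S$ over $\phi$ is attained where $|\Delta|<\Delta_0$. This minimum is therefore strictly increasing in $t$. It tends to zero as $t\to-\infty$, so $S>0$.

The same transversality argument at the exit shows that $\partial_{t'}S$ has a fixed strict sign wherever $\partial_{\phi'}S=0$. The minimum of $S$ over $\phi'$ is positive and tends to zero as $t'\to\infty$. So this sign is negative. ∎

## Appendix B. Proof of lemma 5

We drop the index $m$. Up to orientation,

$$\partial_\tau g\,d\theta\,d\tau=(U_2'\partial_1g-U_1'\partial_2g)\,d\varphi_1d\varphi_2 .$$

So $\Phi$ is holomorphic in $t$ near zero.

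### B.1. Growth for complex $t$

Use the coordinates of $\lambda=0$. For $|t|\le2t_*$,

$$\Phi=\iint u_t\,e^{-ik\theta_t-i\xi\tau_t}\,e^{-ik\theta-i\xi\tau}\,d\theta\,d\tau,\qquad|\theta_t|,|\tau_t|\le C_1t_*^2,$$

where $C_1$ does not depend on $t_*$. By (3) and (5),

$$\|e^{|\tau|/2}u_t\|_{L^2}\le C\|g\|_{H^1},\qquad |u_t|\le Ce^{-|\tau|}\|g\|_{C^1}.$$

Expand the first exponential in its power series, and use

$$\frac{N^{j+l}}{j!\,l!}\le(2C_1t_*^2)^{-j-l}e^{4C_1t_*^2N}.$$

Plancherel's theorem, applied to each term, bounds $e^{-4C_1t_*^2N}\Phi$ in $L^2$ on $|\operatorname{Im}\xi|=1/2$. Cauchy's formula in $t$ then gives

$$\sup_{|t-t_*|\le t_*/4}|\Phi|\le e^{4C_1t_*^2N}\,\Psi(k,\xi),\qquad\|\Psi\|_{L^2}\le C\|g\|_{H^1}. \tag{18}$$

### B.2. Values at the resonances

Let $(k,\xi)\in\Omega$ and $\varpi(t)=k\rho+\xi h$. By (4),

$$\varpi'(t)=\rho_1(k+\mu_0\xi)\big(1+O(t_*/C_0)\big)\qquad\text{for }|t-t_*|\le t_*/2 .$$

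So $\varpi$ is univalent there. For large $N_0$, the image of $|t-t_*|\le t_*/4$ contains a square of half-side $2R$ centered at $\operatorname{Re}\varpi(t_*)$. Here $R=c_1C_0t_*^2N$, and $c_1>0$ is independent of $C_0$ and $t_*$.

Let $t_j$ be a point of the smaller disc with $\varpi(t_j)=2\pi j$. Let $\xi$ vary in the disc of radius $3/4$ around its real part. Then $t_j(\xi)$ is holomorphic, has derivative $O(1/N)$, and is real for real $\xi$. Thus $\operatorname{Im}t_j=O(1/N)$, and

$$|\Phi(k,\xi,t_j(\xi))|\le C\|g\|_{C^1}.$$

For real $\xi$, the character $e^{-ik\theta-i\xi\tau}$ is $f$-invariant at $t=t_j(\xi)$. So $\Phi$ is the integral of this character against $\mathcal Mg$ over a fundamental domain. Hence $|\Phi|\le C\sup_K|\mathcal Mg|$ there, for a compact set $K$ that depends only on $t_*$.

The two-constants theorem gives $|\Phi(k,\xi,t_j)|\le\eta$ at the original $\xi$, where

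$$\eta=C\big(\sup_K|\mathcal Mg|\big)^{\kappa_2}\|g\|_{C^1}^{1-\kappa_2}$$

for an absolute constant $\kappa_2>0$. By (13), $\eta\|g\|_{C^r}\to0$ along the sequence, for every $r$.

### B.3. Interpolation

Put $\varpi_*=\varpi(t_*)$, which has bounded nonzero imaginary part. Regard $\Phi$ as a function of $\varpi$, and integrate

$$\Phi\;\frac{e^{-(\varpi-\varpi_*)^2/4R}\,\sin(\varpi_*/2)}{(\varpi-\varpi_*)\sin(\varpi/2)}\;d\varpi$$

around a rectangle. Its horizontal sides are $\operatorname{Im}\varpi=\pm R$. Its vertical sides pass through odd multiples of $\pi$, at distance $R+O(1)$ from $\varpi_*$. On this contour the kernel is $O(e^{-R/4})$. The residue theorem and (18) give

$$|\Phi(k,\xi,t_*)|\le CN\eta+CNe^{-(c_1C_0/4-4C_1)t_*^2N}\,\Psi .$$

Choose $C_0>16C_1/c_1$. Let $\Phi'$ equal $\Phi$ where the first term is the larger one, and zero elsewhere. Put $\Phi''=\Phi-\Phi'$. The claim on $\Phi''$ is then immediate.

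All $(\theta,\tau)$-derivatives of $\partial_\tau g$ vanish on $\mathcal N_b$, so they are $O(e^{-|\tau|})$. Integration by parts gives $|\Phi|\le C_rN^{-r}\|g\|_{C^{r+1}}$. Therefore

$$\|N^r\Phi'\|^2_{L^2}\le C\eta\,\|N^{2r+1}\Phi\|_{L^1}\le C\eta\,\|g\|_{C^{2r+5}}\to0 .\qquad∎$$

## Appendix C. An elimination lemma

**Lemma 10.** *Let $X_0,\dots,X_m$ be nonvanishing holomorphic vector fields near a point of $\mathbb C^3$, and let $\tau$ be one of the coordinates. Suppose that, for each $j\ne0$, there is no local complex curve or surface near that point to which both $X_0$ and $X_j$ are tangent. Then there are holomorphic germs $a_l$ and holomorphic differential operators $P,P_j$ such that, identically in $G_0,\dots,G_m$,*

$$\Big(\partial_\tau^d+\sum_{l<d}a_l\partial_\tau^l\Big)G_0=P\Big(\sum_jG_j\Big)+\sum_jP_jX_jG_j .$$

*Proof.* We use three standard facts on coherent $\mathcal D$-modules [Ka, Ga].

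- The characteristic variety of a submodule or of a quotient is contained in that of the module.
- Each irreducible component of the characteristic variety is involutive.
- If the characteristic variety lies in the zero section, the module is coherent over the ring $\mathcal O$ of holomorphic functions.

Consider the module with generators $e_0,\dots,e_m$ and relations $X_je_j=0$ and $\sum e_j=0$. Its submodule $\mathcal De_0$ is a quotient of $\mathcal D/\mathcal DX_0$. It is also contained in $\sum_{j\ne0}\mathcal De_j$. So on each component $\Lambda$ of its characteristic variety, the symbols of $X_0$ and of some other $X_j$ vanish.

By involutivity, the projection of $\Lambda$ is invariant under $X_0$ and $X_j$, and the symbol of $[X_0,X_j]$ vanishes on $\Lambda$. The projection is an analytic set. It is not a point, a curve or a surface, so it is open.

If $\Lambda$ were not the zero section, then $X_0$, $X_j$ and $[X_0,X_j]$ would be everywhere dependent. Either the two fields would be parallel, or Frobenius' theorem would give integral surfaces. Both are excluded.

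Hence $\mathcal De_0$ is coherent over $\mathcal O$. Its stalk is Noetherian, so some $\partial_\tau^de_0$ is an $\mathcal O$-linear combination of the lower derivatives. Lifting this relation to the free module gives the identity. ∎

## References

[ADK] A. Avila, J. De Simoi and V. Kaloshin, An integrable deformation of an ellipse of small eccentricity is an ellipse, *Ann. of Math.* 184 (2016).

[BDLGT] M. Bessa, G. Del Magno, J. Lopes Dias, J. P. Gaivão and M. J. Torres, Billiards in generic convex bodies have positive topological entropy, arXiv:2201.01362.

[BDR] S. Bolotin, A. Delshams and R. Ramírez-Ros, Persistence of homoclinic orbits for billiards and twist maps, *Nonlinearity* 17 (2004).

[Be] U. Bessi, An approach to Arnold's diffusion through the calculus of variations, *Nonlinear Anal.* 26 (1996).

[Bi] G. D. Birkhoff, *Dynamical Systems*, AMS, 1927.

[BM] M. Bialy and A. E. Mironov, The Birkhoff–Poritsky conjecture for centrally-symmetric billiard tables, *Ann. of Math.* 196 (2022).

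[BR] S. Bolotin and P. Rabinowitz, A variational construction of chaotic trajectories for a reversible Hamiltonian system, *J. Differential Equations* 148 (1998).

[BW] K. Burns and H. Weiss, A geometric criterion for positive topological entropy, *Comm. Math. Phys.* 172 (1995).

[CR] P. S. Casas and R. Ramírez-Ros, The frequency map for billiards inside ellipsoids, arXiv:1004.5499.

[De] B. Deng, Homoclinic bifurcations with nonhyperbolic equilibria, *SIAM J. Math. Anal.* 21 (1990).

[DeR] A. Delshams and R. Ramírez-Ros, Poincaré–Melnikov–Arnold method for analytic planar maps, *Nonlinearity* 9 (1996).

[DFR] A. Delshams, Yu. Fedorov and R. Ramírez-Ros, Homoclinic billiard orbits inside symmetrically perturbed ellipsoids, *Nonlinearity* 14 (2001).

[DLS] A. Delshams, R. de la Llave and T. M. Seara, Geometric properties of the scattering map of a normally hyperbolic invariant manifold, *Adv. Math.* 217 (2008).

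[DR1] V. Dragović and M. Radnović, Bifurcations of Liouville tori in elliptical billiards, *Regul. Chaotic Dyn.* 14 (2009).

[DR2] V. Dragović and M. Radnović, Periodic ellipsoidal billiard trajectories and extremal polynomials, arXiv:1804.02515.

[Fe] N. Fenichel, Persistence and smoothness of invariant manifolds for flows, *Indiana Univ. Math. J.* 21 (1971).

[Ga] O. Gabber, The integrability of the characteristic variety, *Amer. J. Math.* 103 (1981).

[Gu] E. Gutkin, Billiard dynamics: an updated survey with the emphasis on open problems, arXiv:1301.2547.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[Hu] G. Huang, Interior caustics and rigidity near noncircular ellipses, arXiv:2610.24848.

[Ka] M. Kashiwara, *D-modules and Microlocal Calculus*, AMS, 2003.

[Ko] I. Koval, Local strong Birkhoff conjecture and local spectral rigidity of almost every ellipse, arXiv:2111.12171.

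[KS] V. Kaloshin and A. Sorrentino, On the local Birkhoff conjecture for convex billiards, *Ann. of Math.* 188 (2018).

[Mo] J. Moser, Geometry of quadrics and spectral theory, in *The Chern Symposium 1979*, Springer, 1980.

[O] OpenAI, Rigidity of smooth billiards with a continuous caustic collar, preprint, github.com/openai/math, 2026.

[Pö] J. Pöschel, Integrability of Hamiltonian systems on Cantor sets, *Comm. Pure Appl. Math.* 35 (1982).

[Sc] S. Schecter, Exchange lemmas 1: Deng's lemma, *J. Differential Equations* 245 (2008).

[WWD] H. Waalkens, J. Wiersig and H. R. Dullin, Triaxial ellipsoidal quantum billiards, *Ann. Physics* 276 (1999).
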